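\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\ml}{\mu^{\rm loop}}
\newcommand{\para}[1]{\smallskip\noindent\textbf{#1}}

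\begin{document}

\title{Wrapping probabilities for percolation and CLE on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider critical site percolation on the triangular lattice on a flat torus, and compute the limiting joint law of the homology class and of the number of wrapping clusters. This proves the formulas predicted by Pinson in 1994.

For $\kappa\in(8/3,4]$ we also compute the torus partition function of CLE$_\kappa$ in every sector that contains a non-contractible loop. It agrees, normalisation included, with the modular invariant Coulomb gas formula of Di Francesco, Saleur and Zuber.

Both results come from a trace formula. A torus with non-contractible loops is obtained from a nested CLE in the disk by gluing the unit circle to one of the loops along a Riemann map. The Jacobian of this gluing is the Euler product in the Dedekind $\eta$ function.
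\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

In conformal field theory (CFT), the operator content of a critical model is read off from its partition function on the torus \cite{Cardy}. For loop models this partition function was predicted in 1987 by Di Francesco, Saleur and Zuber \cite{DSZ}, as a sum over the winding sectors of a compactified free field. Their formula has a concrete probabilistic meaning, since it says how many loops wind around the torus and in which direction. For percolation this question was raised by Langlands, Pouliot and Saint-Aubin \cite{LPS}, and Pinson \cite{Pinson} predicted the answer; see also \cite{Arguin,PM,MKP}. Pinson's numbers have become a standard tool for locating percolation thresholds numerically \cite{NZ}.

Since Smirnov's proof of Cardy's formula \cite{Smirnov}, many CFT predictions have become theorems on the conformal loop ensembles CLE$_\kappa$ \cite{She,SW}. Examples are the three-point functions on the sphere \cite{ACSW} and the annulus formulas \cite{ARS,SXZ}. Aru and Lupu \cite{AL} obtained two-point functions of CLE$_4$ that depend on a modular parameter, by turning a computation for the compactified free field into one for Brownian loop soups. Two-point functions in the disk for other values of $\kappa$ followed \cite{JSW,CJSW}. These formulas all live in genus zero. For further recent work on the CLE--CFT correspondence, see \cite{MW,Full}. In genus one there is no boundary from which to start an exploration, and the earlier proofs that we know of concern free-fermionic models \cite{FF,BdT,Dub}.

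This article has three main results. The first is Pinson's formula, together with the law of the number of wrapping clusters. The second is the formula of \cite{DSZ} for simple CLE$_\kappa$, in all sectors with non-contractible loops. The third is an exact construction of these loops from a CLE in the disk, and it explains the other two.

To state them, fix $\tau$ with $\Im\tau>0$, and let $\Lambda=\Z+\tau\Z$ and $T=\C/\Lambda$. We identify $H_1(T,\Z)$ with $\Lambda$. For $\omega=a+b\tau$ we write $\gcd(\omega)=\gcd(a,b)$, with $\gcd(0)=0$, and we call $\omega$ primitive if $\gcd(\omega)=1$. Let $\eta(\tau)=e^{\pi i\tau/12}\prod_{l\ge1}(1-e^{2\pi il\tau})$ be the Dedekind function. The weights of the winding sectors of the compactified free field, and their sum, are
$$
\cG_g(\omega)=\sqrt{\frac{g}{\Im\tau}}\;\frac{1}{|\eta(\tau)|^2}\exp\Big(-\frac{\pi g|\omega|^2}{\Im\tau}\Big),
\qquad
Z(g)=\sum_{\omega\in\Lambda}\cG_g(\omega).
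$$

Let $\Lambda_\delta$ be a sublattice of the triangular lattice of mesh $\delta$, with a basis that converges to $(1,\tau)$. We use this basis to identify $\Lambda_\delta$ with $\Lambda$. Colour the sites of $\C/\Lambda_\delta$ black or white, independently with probability $1/2$. The black cycles generate a subgroup $H^\delta$ of $\Lambda$, which is $\{0\}$, or $\Lambda$, or $\Z\alpha$ with $\alpha$ primitive. Let $M^\delta_\alpha$ be the number of black clusters whose cycles generate $\Z\alpha$.

\begin{theorem}[Wrapping probabilities of critical percolation]\label{thm:perc}
For every primitive $\alpha\in\Lambda$ and every $m\ge1$,
\begin{equation}\label{eq:number}
\lim_{\delta\to0}\P(M^\delta_\alpha=m)=\sum_{l\ge m}(-1)^{l-m}\frac{2l}{l+m}\binom{l+m}{2m}\,\cG_{2/3}(l\alpha).
\end{equation}
Further, Pinson's formulas hold:
\begin{gather}
\lim_{\delta\to0}\P(H^\delta=\Z\alpha)=\sum_{l\in\Z}\Big(\cos\frac{2\pi l}{3}-(-1)^l\Big)\cG_{2/3}(l\alpha),\label{eq:pinson1}\\
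\lim_{\delta\to0}\P(H^\delta=\{0\})=\lim_{\delta\to0}\P(H^\delta=\Lambda)=\tfrac12\big(Z(8/3)-Z(2/3)\big).\label{eq:pinson2}
\end{gather}
\end{theorem}

For the square torus $\tau=i$, formula \eqref{eq:pinson1} with $\alpha=1$ gives $0.169415\ldots$, and \eqref{eq:pinson2} gives $0.309526\ldots$

We now turn to simple CLE. Throughout, the central charge and the loop weight are
$$
c=1-\frac{3(\kappa-4)^2}{2\kappa},\qquad n=-2\cos(4\pi/\kappa).
$$
For $\kappa\in(8/3,4]$, the loops of a nested CLE$_\kappa$ around a point can be described as follows. They are sampled from the SLE$_\kappa$ loop measure, and each annulus between them is weighted by the probability that a Brownian loop soup in it has no non-contractible cluster (Lemma \ref{lem:soup}). Both ingredients make sense on $T$, the first one as the Malliavin--Kontsevich--Suhov measure \cite{KS,Zhan}. We write $\cZ_{\alpha,k}$ for the resulting mass of configurations with $k$ non-contractible loops of class $\pm\alpha$. The precise definition is Definition \ref{def:Z}. It involves no adjustable constant and no choice of a basis of $\Lambda$.

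\begin{theorem}[Torus partition function of CLE$_\kappa$]\label{thm:cle}
Let $\kappa\in(8/3,4]$. For every primitive $\alpha\in\Lambda$ and every $k\ge1$,
\begin{equation}\label{eq:Zk}
\cZ_{\alpha,k}=n^k\sum_{i\ge0}(-1)^i\,\frac{k+2i}{k+i}\binom{k+i}{i}\,\cG_{1/\kappa}\big((k+2i)\alpha\big).
\end{equation}
In particular, if the weight of the non-contractible loops is changed from $n$ to $2\cos\chi$, then
$$
\sum_{\pm\alpha}\sum_{k\ge1}\Big(\frac{2\cos\chi}{n}\Big)^k\cZ_{\alpha,k}=Z_{\rm DSZ}(\chi)-Z_{\rm DSZ}(\pi/2),
$$
where $Z_{\rm DSZ}(\chi)=\sum_{\omega\in\Lambda}\cos(\chi\gcd(\omega))\,\cG_{1/\kappa}(\omega)$ is the partition function of \cite{DSZ}.
\end{theorem}

The constant $Z_{\rm DSZ}(\pi/2)$ is the predicted mass of the configurations with no non-contractible loop. We do not treat this sector for $\kappa\le4$. For percolation we recover it because probabilities add up to one.

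\begin{theorem}[Gluing a CLE into a torus]\label{thm:glue}
Let $\kappa\in(8/3,4]$, and let $\ell_1,\dots,\ell_k$ be the first $k$ loops around $0$ of a nested CLE$_\kappa$ in the unit disk $\D$. Let $g$ map $\D$ conformally onto the interior of $\ell_k$, with $g(0)=0$ and with $\arg g'(0)$ uniform and independent of the loops. Set $q=g'(0)$, and let $f$ be the univalent solution of
$$
f\circ g=qf,\qquad f(0)=0,\quad f'(0)=1 .
$$
Project $f(\ell_1),\dots,f(\ell_k)$ to the torus $\C^*/q^{\Z}$ and shift them by an independent uniform element of this torus. Given $q$, the result is distributed according to the normalised measure of Definition \ref{def:Z}, for $k$ loops in the class of the unit circle.
\end{theorem}

In this construction $|q|$ is the conformal radius of $\ell_k$, whose law was found by Schramm, Sheffield and Wilson \cite{SSW}. Let $p_k$ be the density of $t=\log(1/|q|)$. The identity behind \eqref{eq:Zk} is
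\begin{equation}\label{eq:master}
\cZ_{\alpha,k}=\frac tk\;\frac{|q|^{-c/12}}{\prod_{l\ge1}|1-q^l|^2}\;p_k(t).
\end{equation}
The other factors have the following origin.
\begin{itemize}
\item The factor $t/k$ accounts for the position of the loop along which we cut, and for its choice among the $k$ loops.
\item The Casimir factor $|q|^{-c/12}$ comes from the Brownian loops that wind around a cylinder.
\item The Euler product, which in CFT counts Virasoro descendants, is the Jacobian of the map $f\mapsto f-q^{-1}f\circ g$ on Taylor coefficients.
\end{itemize}

Several ideas in the proof have a history. Viewing a torus as the trace of an annulus goes back to Segal \cite{Segal}. Nested CLE loops were studied as a Markov chain by Kemppainen and Werner \cite{KW}, and the restriction property of percolation loops was observed by Werner \cite{Wer}. Computing the trace of a composition operator at its fixed point is the method of Atiyah--Bott and Ruelle \cite{AtB,Rue}. Baverez and Jego \cite{BJ} showed that the Taylor coefficients of SLE loops carry Virasoro modules, although we use no representation theory. Our contribution is a fixed point formula for conformally invariant kernels on loops, and its application to the torus.

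The plan is as follows. Section \ref{sec:prelim} collects the planar inputs. Section \ref{sec:trace} contains the trace formula. We apply it to percolation in Section \ref{sec:perc} and to simple CLE in Section \ref{sec:cle}.

\section{Background and preliminary lemmas}\label{sec:prelim}

The first subsection lists the objects and the results that we quote. The others contain consequences of known results, in the form in which we need them.

\subsection{Objects, notation and references}\

\para{Univalent maps.}
Let $\cU$ be the set of univalent maps $f:\D\to\C$ with $f(0)=0$, with the topology of locally uniform convergence. The subset $\cS$ where $f'(0)=1$ is compact. By Koenigs' theorem, if $g\in\cU$ maps $\D$ into itself and $q=g'(0)$ satisfies $|q|<1$, then there is a unique $f\in\cS$ with $f\circ g=qf$. We call it the Koenigs function of $g$.

\para{Rings and chains.}
A \emph{ring} is a compact connected set $L\subset\C^*$ that separates $0$ from $\infty$. We write $U(L)$ for the component of $0$ in $\C\setminus L$, and $\CR(L)$ for the conformal radius of $U(L)$ seen from $0$. We write $L\succ L'$ if $L'\subset U(L)$. A \emph{chain} is a tuple of rings $X=(L_1\succ\dots\succ L_k)$. For a chain we set $U(X)=U(L_k)$ and $\CR(X)=\CR(L_k)$, and $X\subset D$ means that all its rings lie in $D$. The largest modulus of a point of $L$ or $X$ is denoted by $\|L\|$ or $\|X\|$. Chains carry the Hausdorff topology, for which $\CR$ is continuous.

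\para{Tori.}
For a primitive $\alpha$, complete $\alpha$ to a positively oriented basis $(\alpha,\beta)$ of $\Lambda$, and set
$$
q_\alpha=e^{2\pi i\beta/\alpha},\qquad t_\alpha=\log\frac1{|q_\alpha|}=\frac{2\pi\Im\tau}{|\alpha|^2},\qquad E(q)=\prod_{l\ge1}|1-q^l|^2 .
$$
The map $z\mapsto e^{2\pi iz/\alpha}$ identifies the cylinder $\C/\alpha\Z$ with $\C^*$, and $T$ with $\C^*/q_\alpha^{\Z}$. A simple loop of class $\pm\alpha$ lifts to a family $(q_\alpha^jL)_{j\in\Z}$ of disjoint loops around $0$.

\para{Nested CLE.}
Let $\kappa\in(8/3,8)$, and let $L_1,L_2,\dots$ be the loops of a nested CLE$_\kappa$ in $\D$ that wind around $0$. By \cite[Theorem 1]{SSW}, $\log(1/\CR(L_k))$ is a sum of $k$ independent copies of a positive variable $B$ with
\begin{equation}\label{eq:ssw}
\E[e^{-\lambda B}]=\frac{n}{2\cosh\big(b\sqrt{2(\lambda-\lambda_0)}\big)},\qquad b=\frac{2\pi}{\sqrt\kappa},\quad\lambda_0=\frac{1-c}{12}.
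\end{equation}
The characteristic function of $B$ is integrable, so this sum has a bounded continuous density $p_k$ on $\R$. On compact sets $p_k$ decays geometrically in $k$, since $e^{-t}p_k(t)\le\|p_1\|_\infty\E[e^{-B}]^{k-1}$.

\para{Percolation.}
We colour hexagons, so that interfaces are disjoint simple loops. An interface around $0$ is \emph{positive} if it has black on the side facing $0$. We use the RSW and BK inequalities and the following facts.
\begin{enumerate}
\item[(P1)] Fix $r_0>0$. Outside an event whose probability tends to $0$ as $\delta\to0$ and then $\eps\to0$, no ball of radius $\eps$ in a given bounded region has six alternating arms to distance $r_0$. Likewise, no such ball centred on the boundary of a smooth domain has three alternating arms inside the domain \cite{CN,Nolin}.
\item[(P2)] In a Jordan domain with monochromatic boundary condition, the interfaces converge to nested CLE$_6$. In the plane they converge to a full-plane limit \cite{Smirnov,CN}.
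\item[(P3)] The quad crossings converge jointly with the interfaces. The limit is conformally invariant in simply connected domains, and crossings and loops determine each other \cite{GPS,HS}.
\item[(P4)] If a domain is cut along finitely many smooth arcs, then the limiting crossing configurations in the pieces are independent and determine the whole configuration \cite[Theorem 1.19]{SS}.
\end{enumerate}
We denote by $\mu$ the expected counting measure of the positive loops around $0$ in the full-plane limit, and by $\mu_D$ its restriction to the loops contained in $D$.

\para{Loop soups and the SLE loop measure.}
Let $\kappa\in(8/3,4]$, and let $\ml$ be the Brownian loop measure \cite{LW}. The loop soup in $D$ is the Poisson process of intensity $\frac c2\ml$, restricted to the loops in $D$. For simply connected $D$, the outer boundaries of its outermost clusters form a CLE$_\kappa$. In $\D$, no cluster touches the boundary, and the number of clusters with diameter above a given size has exponential tails \cite{SW}.

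For simply connected $D$, let $\sigma_D$ be the expected counting measure of the outer boundaries of \emph{all} clusters. For a loop $\ell\subset D\cap D'$, set
$$
m(\ell;D,D')=\ml(\gamma\cap\ell\ne\emptyset,\ \gamma\subset D,\ \gamma\not\subset D')-\ml(\gamma\cap\ell\ne\emptyset,\ \gamma\subset D',\ \gamma\not\subset D).
$$
Both terms are finite, and $m(\ell;D,D')+m(\ell;D',D'')=m(\ell;D,D'')$. If $D'\subset D$, a cluster in $D'$ remains a cluster in $D$ exactly when no additional Brownian loop hits its outer boundary. This gives the restriction formula
\begin{equation}\label{eq:restr}
\sigma_{D'}(d\ell)=e^{\frac c2m(\ell;D,D')}\sigma_D(d\ell)\qquad\text{on }\{\ell\subset D\cap D'\}.
\end{equation}
We use \eqref{eq:restr} to define $\sigma_A$ for annuli $A$. The resulting family is the SLE$_\kappa$ loop measure, and it is invariant under all conformal maps, including those between annuli \cite{KW,Zhan,ACSWloop,BJ}.

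Finally, for an annulus $A$, let $\varpi(A)$ be the probability that no finite connected union of loops of the soup in $A$ separates the two boundary components. Conditioning on this event is how CLE in an annulus is defined in \cite{SWW}.

\subsection{Percolation loops in the plane and on a cylinder}

\begin{lemma}\label{lem:mu}
For every $f\in\cU$ we have $f_*\mu_\D=\mu_{f(\D)}$. The image of $\mu_\D$ under $\log(1/\CR)$ has density $\sum_{m\ge1}p_{2m}$, with $\kappa=6$.
\end{lemma}

\begin{proof}
Let $D\ni0$ be a smooth Jordan domain, and recolour black all hexagons outside $D$. By (P2), the interfaces around $0$ converge to the loops $L_1,L_2,\dots$ of a nested CLE$_6$ in $D$. The positive ones are $L_2,L_4,\dots$. If a positive interface came close to $\partial D$, it would create three arms there, coloured white, black and white. This is excluded by (P1). Hence $L_2,L_4,\dots$ are exactly the positive loops around $0$ of the full-plane limit that lie in $D$, and $\mu_D$ is the sum of their laws.

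Taking $D=\D$ gives the second claim. The first follows from the conformal invariance of CLE$_6$, applied to $r\D$ and $f(r\D)$ with $r\uparrow1$.
\end{proof}

In particular, $\mu$ is invariant under $z\mapsto az$ for all $a\in\C^*$. We also need that the same measure arises on a lattice cylinder. Let $\alpha_\delta\to\alpha\ne0$ be lattice vectors. Map percolation on $\C/\alpha_\delta\Z$ to $\C^*$ by $z\mapsto e^{2\pi iz/\alpha_\delta}$, and let $\mu^\delta$ be the expected counting measure of its positive interfaces around $0$.

\begin{lemma}\label{lem:cyl}
For $0<r<R$, the restrictions of $\mu^\delta$ to $\{r\le\|L\|\le R\}$ converge weakly, for the uniform topology on loops, to the restriction of $\mu$. This restriction is finite.
\end{lemma}

\begin{proof}
By RSW and BK, the number of loops concerned has exponential tails, uniformly in $\delta$, and with high probability these loops stay in a compact subset of $\C^*$. The interfaces are tight by \cite{AB}. By scale invariance, $\mu$ does not charge $\{\|L\|=r\}$ or $\{\|L\|=R\}$. So it suffices to show that every subsequential limit of the interfaces on the cylinder is mapped to the full-plane limit.

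Consider first the planar limit and a piecewise smooth Jordan domain $V$. By (P3) and (P4), the collection of interface arcs inside $V$ is a function of the crossings inside and outside $V$. The arcs and the crossings inside are jointly independent of the crossings outside. Hence the arcs are a function of the crossings inside $V$ only.

Now tile the cylinder by small squares, and take the subsequential limit jointly with the crossings in all $2\times2$ blocks of squares. In each block it has the planar law. Thus the configurations in the squares are independent, and by (P4) the arcs in a block are a given function of the configurations in its four squares. The blocks overlap and no arc is traced twice, so these arcs determine the loops.

The full-plane limit has the same description for the image of the tiling in $\C^*$. By the conformal invariance in (P3), the exponential map transports both the law in each square and the function attached to each block. The two laws therefore coincide.
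\end{proof}

\subsection{The transition kernel of simple nested CLE}

The next lemma is essentially contained in \cite{KW}. We include the argument.

\begin{lemma}\label{lem:soup}
Let $\kappa\in(8/3,4]$. Then $\varpi(A)$ is a positive continuous function of the modulus of $A$. In a simply connected domain $D\ni0$, the CLE$_\kappa$ loop around $0$ has law
$$
\1_{\{\ell\text{ surrounds }0\}}\;\varpi\big(D\setminus\overline{U(\ell)}\big)\,\sigma_D(d\ell).
$$
\end{lemma}

\begin{proof}
By conformal invariance, $\varpi$ depends only on the modulus and we may take $D=\D$. Write $A_{r,R}=\{r<|z|<R\}$. With positive probability the CLE loop around $0$ does not surround $r\D$, so $\varpi(A_{r,1})>0$. Further, $\varpi(A_{r,1-\eps})-\varpi(A_{r,1})$ is non-negative, and it is at most the probability that some cluster in $\D$ of diameter at least $r$ comes within $\eps$ of $\partial\D$. This tends to $0$ with $\eps$, uniformly for $r$ bounded away from $0$. Continuity follows.

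For a loop $\ell$ around $0$, let $V_j(\ell)$ be the filled union of the closed dyadic squares of side $2^{-j}$ that meet $\overline{U(\ell)}$. Fix a set $V$. The cluster boundaries $\ell$ with $V_j(\ell)=V$ are determined by the Brownian loops that meet $V$, and the other loops form an independent soup in $\D\setminus V$. Hence $\varpi(\D\setminus V_j(\ell))\sigma_\D(d\ell)$ is the expected counting measure of the cluster boundaries $\ell$ that are not surrounded by a finite connected union of loops avoiding $V_j(\ell)$.

A cluster that surrounds $\ell$ has a finite subcluster that surrounds $\ell$ \cite[Theorem 4.1]{BCL}, and almost surely its loops do not touch $\ell$. So, as $j\to\infty$, the above condition becomes the condition that $\ell$ is outermost. We conclude by dominated convergence on the loops with diameter above a given size.
\end{proof}

\subsection{Two calculations with theta series}

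\begin{lemma}\label{lem:theta}
Let $\kappa\in(8/3,8)$, let $\alpha$ be primitive, and take $q=q_\alpha$ and $t=t_\alpha$. Then the right-hand sides of \eqref{eq:Zk} and \eqref{eq:master} are equal.
\end{lemma}

\begin{proof}
For $x>0$ we have $(2\cosh x)^{-k}=\sum_{i\ge0}(-1)^i\binom{k+i-1}{i}e^{-(k+2i)x}$. Also, $e^{-a\sqrt{2\lambda}}$ is the Laplace transform of $a(2\pi t^3)^{-1/2}e^{-a^2/2t}$. Inverting the $k$-th power of \eqref{eq:ssw} term by term gives
$$
\frac tk\,p_k(t)=n^ke^{\lambda_0t}\frac{b}{\sqrt{2\pi t}}\sum_{i\ge0}(-1)^i\,\frac{k+2i}{k+i}\binom{k+i}{i}e^{-(k+2i)^2b^2/2t}.
$$
Put $\tau'=\beta/\alpha$, so that $t=2\pi\Im\tau'$. Then
$$
\frac{b}{\sqrt{2\pi t}}=\frac1{\sqrt{\kappa\Im\tau'}},\qquad
\frac{b^2}{2t}=\frac{\pi|\alpha|^2}{\kappa\Im\tau},\qquad
\frac{|q|^{-c/12}e^{\lambda_0t}}{E(q)}=\frac1{|\eta(\tau')|^2}.
$$
It remains to use that $\sqrt{\Im\tau}\,|\eta(\tau)|^2$ is modular invariant.
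\end{proof}

Sums of \eqref{eq:Zk} over $k$ are computed with the Chebyshev identity
\begin{equation}\label{eq:cheb}
\sum_{\substack{k,i\ge0\\k+2i=j}}(-1)^i\frac{j}{k+i}\binom{k+i}{i}(2\cos\chi)^k=2\cos(j\chi),\qquad j\ge1 .
\end{equation}
The contribution of $k=0$ is $2\cos(j\pi/2)$. The coefficients grow at most exponentially in $j$, so the Gaussian weights make all the sums below absolutely convergent. The next identity is classical, and is used in \cite{Pinson}.

\begin{lemma}\label{lem:euler}
We have $Z(6)-Z(2/3)=2$.
\end{lemma}

\begin{proof}
Write $Q^x=e^{2\pi i\tau x}$. By Poisson summation,
$$
|\eta(\tau)|^2Z(g)=\sum_{a,a'\in\Z}Q^{(a/\sqrt g+a'\sqrt g)^2/4}\;\overline{Q^{(a/\sqrt g-a'\sqrt g)^2/4}} .
$$
The exponents are $u^2/24$ and $v^2/24$, where $(u,v)$ runs over the integer pairs with $v\equiv u\bmod12$ for $g=6$, and with $v\equiv5u\bmod12$ for $g=2/3$. Let $\Theta_r=\sum_{u\equiv r\bmod 12}Q^{u^2/24}$. Then $\Theta_r=\Theta_{-r}$, and $5r\equiv\pm r$ unless $r\equiv\pm1,\pm5$. So $|\eta|^2(Z(6)-Z(2/3))=2|\Theta_1-\Theta_5|^2$. Euler's pentagonal theorem states that $\Theta_1-\Theta_5=\eta$.
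\end{proof}

\section{A trace formula for conformally invariant kernels}\label{sec:trace}

In this section no model is fixed. Let $\nu$ be a measure on chains of a given length, invariant under $z\mapsto az$ for all $a\in\C^*$. For simply connected $D$ with $0\in D\ne\C$, let $K(D,X)\ge0$ be measurable in $X$. We assume that it vanishes unless $X\subset D$, and that $K(aD,aX)=K(D,X)$. Set $\nu_D(dX)=K(D,X)\nu(dX)$. We think of $\nu_D$ as a transition from the domain $D$ to the smaller domain $U(X)$, and we make four hypotheses.
\begin{enumerate}
\item[(H1)] \emph{Conformal invariance.} For all $f\in\cS$ we have $f_*\nu_\D=\nu_{f(\D)}$.
\item[(H2)] \emph{Local bounds.} For all $R$ we have $\nu(\CR(X)\ge1,\ \|X\|\le R)<\infty$. For each $r<1$, the quantity $K(f(\D),X)$ is bounded uniformly over $f\in\cU$ and $X\subset f(r\D)$.
\item[(H3)] \emph{Continuity.} For each $X$, the function $f\mapsto K(f(\D),X)$ is continuous at every $f\in\cU$ with $X\subset f(\D)$.
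\item[(H4)] \emph{Conformal radius.} For $r<1$, the image of $\1_{\{X\subset r\D\}}\nu_\D(dX)$ under $\log(1/\CR)$ has a continuous density $p^{(r)}$. As $r\uparrow1$, these densities converge pointwise to a function $p$.
\end{enumerate}

By scale invariance, $\nu$ is the image of $ds\otimes\nu^\sharp(dX)$ under $(s,X)\mapsto e^{-s}X$, where $s\in\R$ and $\nu^\sharp$ is a measure on the chains with $\CR(X)=1$. By (H2), $\nu^\sharp(\|X\|\le R)$ is finite for all $R$. The trace of the transition, twisted by the dilation $q$, is
$$
\Tr(q)=\int K\big(q^{-1}U(X),X\big)\,\nu^\sharp(dX).
$$
The integrand is scale invariant, and it vanishes unless $X$ fits inside a fundamental annulus of $\C^*/q^\Z$. In particular, with $t=\log(1/|q|)$,
\begin{equation}\label{eq:fund}
\int K\big(q^{-1}U(X),X\big)\,\1_{\{|q|<\|L_k\|\le1\}}\,\nu(dX)=t\,\Tr(q),
\end{equation}
where $L_k$ is the last ring of $X$.

\begin{theorem}[Trace formula]\label{thm:trace}
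Under (H1)--(H4), for every $q$ with $0<|q|<1$,
$$
\Tr(q)=\frac{p(\log(1/|q|))}{E(q)} .
$$
\end{theorem}

We derive this from a change of variables. Given a chain $X$ and an angle $\theta$, put $q=\CR(X)e^{i\theta}$. Let $g_{X,\theta}\in\cU$ be the map onto $U(X)$ with derivative $q$ at $0$, and let
$$
F_{X,\theta}=q^{-1}g_{X,\theta}\in\cS .
$$
This is a bounded map onto $q^{-1}U(X)$. Suppose that $X\subset q^{-1}U(X)$, and let $Y=F_{X,\theta}^{-1}(X)$. Then $Y$ is a chain in $\D$ with the same conformal radius as $X$, and $F_{X,\theta}\circ g_{Y,\theta}=qF_{X,\theta}$. So $X$ is recovered from $(Y,\theta)$ as the image of $Y$ under the Koenigs function of $g_{Y,\theta}$.

\begin{prop}[Jacobian of the gluing]\label{prop:jac}
Under (H1)--(H3), for every measurable $H\ge0$,
$$
\iint H\big(F_{X,\theta}^{-1}(X),\theta\big)\,K\big(q^{-1}U(X),X\big)\,\nu(dX)\,d\theta=\iint\frac{H(Y,\theta)}{E(q)}\,\nu_\D(dY)\,d\theta .
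$$
Here $q=\CR(X)e^{i\theta}$ on the left and $q=\CR(Y)e^{i\theta}$ on the right.
\end{prop}

Both proofs use the following observation. For a function $H$ and $f\in\cU$, define
$$
\Psi_H(f,X,\theta)=K(f(\D),X)\,H(f^{-1}(X),\theta)
$$
if $X\subset f(\D)$, and $\Psi_H(f,X,\theta)=0$ otherwise.

\begin{claim}\label{claim:cont}
Suppose that $H$ is bounded and continuous, and vanishes unless $\|Y\|\le r$, for some $r<1$. Then $\Psi_H$ is bounded, and it is continuous in $f\in\cU$.
\end{claim}

\begin{proof}
Boundedness follows from (H2). At a map $f$ with $X\subset f(\D)$, continuity follows from (H3). Suppose now that $f_j\to f$ and that $\Psi_H(f_j,X,\theta)\ne0$ for infinitely many $j$. Then $X\subset f_j(r\overline\D)$ for these $j$, and so $X\subset f(r\overline\D)$. Hence $\Psi_H$ vanishes in a neighbourhood of any $f$ with $X\not\subset f(\D)$.
\end{proof}

We first show how the theorem follows from the proposition.

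\begin{proof}[Proof of Theorem \ref{thm:trace}]
Take $r<r'<1$ and a continuous function $\zeta$ with $\1_{[0,r]}\le\zeta\le\1_{[0,r')}$. Define
$$
\Tr_\zeta(q)=\int K\big(q^{-1}U(X),X\big)\,\zeta\big(\|f_{q,X}^{-1}(X)\|\big)\,\nu^\sharp(dX),\qquad f_{q,X}=q^{-1}g_{X,0}.
$$
By Claim \ref{claim:cont}, the integrand is bounded, and it is continuous in $q$. By the growth theorem, it vanishes unless $\|X\|\le r'(1-r')^{-2}|q|^{-1}$. So $\Tr_\zeta$ is continuous.

Apply Proposition \ref{prop:jac} with $H=h(q)\zeta(\|Y\|)$, for an arbitrary measurable $h\ge0$. The left-hand side is $\iint(h\Tr_\zeta)(e^{-s+i\theta})\,ds\,d\theta$. Hence, for almost every $q=e^{-s+i\theta}$,
$$
p^{(r)}(s)\le E(q)\Tr_\zeta(q)\le p^{(r')}(s).
$$
All three functions are continuous, so this holds for every $q$. Now let $r\uparrow1$, with $\zeta$ increasing. The outer terms tend to $p(s)$, and $\Tr_\zeta(q)$ increases to $\Tr(q)$.
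\end{proof}

\subsection{Proof of Proposition \ref{prop:jac}}

Hypothesis (H1) is a change of variables by a fixed map $f$. We need it for the map $F_{X,\theta}$, which depends on $X$. The idea is to match only the first $N$ Taylor coefficients of the two maps, which is a finite-dimensional problem, and then to let $N\to\infty$.

It suffices to treat a bounded continuous $H$ that vanishes unless $\|Y\|\le r$ and $\CR(Y)\ge r_0$, where $r<1$ and $r_0>0$. Indeed, by (H2) the measure on the right-hand side is finite on such sets, and these sets exhaust the chains in $\D$.

\para{Step 1: coefficient bodies.}
For $f(z)=z+\sum_{l\ge2}a_lz^l$ in $\cS$, let $J_Nf=(a_2,\dots,a_N)$. The set $B_N=J_N(\cS)$ is a compact subset of $\C^{N-1}$. Since $J_N$ is a continuous map on a compact metric space, there is a Borel map $a\mapsto f_a$ from $B_N$ to $\cS$ with $J_Nf_a=a$.

If $f\in\cS$ is bounded, then $J_Nf$ lies in the interior of $B_N$. To see this, let $P(z)=z+b_2z^2+\dots+b_Nz^N$ with small coefficients. Then $P\circ f\in\cS$, and the points $J_N(P\circ f)$ cover a neighbourhood of $J_Nf$.

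\para{Step 2: an exact identity.}
Let $Y\subset\D$ be a chain, let $f\in\cS$, and write $g=g_{Y,\theta}$ and $q=g'(0)$. Then $g_{f(Y),\theta}=f\circ g$, and so
$$
F_{f(Y),\theta}=q^{-1}f\circ g .
$$
The $l$-th Taylor coefficient of this map is $q^{l-1}a_l$ plus an affine function of $a_2,\dots,a_{l-1}$. Thus
$$
J_NF_{f(Y),\theta}=A_{Y,\theta}(J_Nf),
$$
where $A_{Y,\theta}$ is an affine map of $\C^{N-1}$. Its linear part is triangular, with diagonal entries $q,q^2,\dots,q^{N-1}$.

Let $\rho_\eps$ be a continuous probability density on $\C^{N-1}$, supported in the ball of radius $\eps$. For each $a\in B_N$ and each $\theta$, we apply (H1) with the map $f_a$ to the function $X\mapsto H(f_a^{-1}(X),\theta)\,\rho_\eps(a-J_NF_{X,\theta})$. Integrating over $a$ and $\theta$ gives
\begin{multline}\label{eq:key}
\iint\Big[\int_{B_N}\Psi_H(f_a,X,\theta)\,\rho_\eps(a-J_NF_{X,\theta})\,da\Big]\nu(dX)\,d\theta\\
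=\iint H(Y,\theta)\Big[\int_{B_N}\rho_\eps(a-A_{Y,\theta}a)\,da\Big]\nu_\D(dY)\,d\theta .
\end{multline}
We now let $\eps\to0$ and then $N\to\infty$ on both sides.

\para{Step 3: the right-hand side.}
The affine map $a\mapsto a-A_{Y,\theta}a$ has real Jacobian
$$
E_N(q)=\prod_{l=1}^{N-1}|1-q^l|^2 .
$$
Its unique zero is $J_Nf$, where $f$ is the Koenigs function of $g=g_{Y,\theta}$. On the support of $H$ we have $g(\D)\subset r\D$, so $f=q^{-1}f\circ g$ is bounded. By Step 1, the zero lies in the interior of $B_N$. Therefore the bracket is at most $1/E_N(q)$, and it equals $1/E_N(q)$ for small $\eps$.

Since $|q|\le r$, we have $E_N(q)\ge\prod_{l\ge1}(1-r^l)^2>0$. By dominated convergence, the right-hand side of \eqref{eq:key} tends to the right-hand side of the proposition.

\para{Step 4: the left-hand side.}
Fix $(X,\theta)$ and write $F=F_{X,\theta}$. This map is bounded, so by Step 1 the density $\rho_\eps(\cdot-J_NF)$ has mass one on $B_N$ for small $\eps$. Since $\cS$ is compact and its elements are determined by their coefficients, the sets
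$$
\{f\in\cS:\ |J_Nf-J_NF|\le\eps\}
$$
shrink to $\{F\}$ as $\eps\to0$ and $N\to\infty$. By Claim \ref{claim:cont}, the bracket therefore tends to
$$
\Psi_H(F,X,\theta)=K(q^{-1}U(X),X)\,H(F^{-1}(X),\theta).
$$
The bracket is uniformly bounded. It vanishes unless $\CR(X)\ge r_0$ and $\|X\|\le r(1-r)^{-2}$, and this set has finite $\nu$-measure by (H2). By dominated convergence, the left-hand side of \eqref{eq:key} tends to the left-hand side of the proposition.\qed

\section{Wrapping clusters of critical percolation}\label{sec:perc}

In this section $\kappa=6$, so that $c=0$ and $n=1$. Fix a primitive $\alpha$, and write $q=q_\alpha$, $t=t_\alpha$ and $M=M^\delta_\alpha$. We prove Theorem \ref{thm:perc} by computing the factorial moments of $M$.

For $j\ge1$, let $\nu_j$ be the restriction of $\mu^{\otimes j}$ to chains, and let $K(D,X)=\1_{\{X\subset D\}}$. Denote the corresponding trace by $\Tr_j$. The link with the lattice is the following.

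\begin{prop}\label{prop:moments}
For every $j\ge1$, we have $\displaystyle\lim_{\delta\to0}\E\binom Mj=\frac tj\Tr_j(q)$.
\end{prop}

We also need a tail bound.

\begin{lemma}\label{lem:tail}
There are constants $C,C'>0$ such that, for all small $\delta$ and all $x>0$,
$$
\P\big(|\alpha'|M^\delta_{\alpha'}\ge x\text{ for some primitive }\alpha'\big)\le Ce^{-x/C'} .
$$
\end{lemma}

\begin{proof}
Cover the torus by a fixed finite family of small balls, such that the concentric balls of twice the radius are embedded. This defines a finite family of annuli. A simple cycle of class $\alpha'$ contains at least a constant times $|\alpha'|$ disjoint crossings of these annuli. On the event in the statement, one of the annuli thus has at least a constant times $x$ disjoint black crossings. We conclude by RSW and BK.
\end{proof}

We deduce the theorem first, and prove the proposition afterwards.

\begin{proof}[Proof of Theorem \ref{thm:perc}]
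We check the hypotheses of Theorem \ref{thm:trace}. Hypotheses (H1) and (H2) follow from Lemma \ref{lem:mu}. Hypothesis (H3) holds because $X\subset f(\D)$ is an open condition on $f$.

For (H4), integrate over $L_1,\dots,L_j$ in turn, applying Lemma \ref{lem:mu} in $\D,U(L_1),\dots,U(L_{j-1})$. The image of $\1_{\{X\subset\D\}}\nu_j$ under $\log(1/\CR)$ then has the continuous density
$$
p=\Big(\sum_{m\ge1}p_{2m}\Big)^{*j}=\sum_{m\ge j}\binom{m-1}{j-1}p_{2m}.
$$
By scaling, $p^{(r)}(s)=p(s-\log(1/r))$, so (H4) holds.

Since $\frac1j\binom{m-1}{j-1}=\frac1m\binom mj$, Theorem \ref{thm:trace} and Proposition \ref{prop:moments} give
$$
\lim_{\delta\to0}\E\binom Mj=\sum_{m\ge j}\binom mj w_m,\qquad w_m=\frac tm\,\frac{p_{2m}(t)}{E(q)} .
$$
By Lemma \ref{lem:theta}, $w_m$ is twice the right-hand side of \eqref{eq:Zk} for $k=2m$. As $2\cG_{1/6}(2\omega)=\cG_{2/3}(\omega)$, it equals the right-hand side of \eqref{eq:number}. In particular $w_m$ decays faster than exponentially in $m$.

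By Lemma \ref{lem:tail}, $M$ is tight and its powers are uniformly integrable. So any subsequential limit $M'$ satisfies
$$
\E[(1+u)^{M'}]=1+\sum_{m\ge1}w_m\big((1+u)^m-1\big),\qquad u\ge0 .
$$
Comparing coefficients gives $\P(M'=m)=w_m$ for $m\ge1$, which is \eqref{eq:number}. Summing over $m$ with the help of \eqref{eq:cheb} at $\chi=\pi/3$ gives \eqref{eq:pinson1}.

Suppose now that there is no non-contractible interface. Removing the disks bounded by the interfaces leaves a single cluster, which carries all of the homology. Then $H^\delta=\Lambda$ if this cluster is black, and $H^\delta=\{0\}$ if it is white. By colour symmetry the two events have the same probability. If there is a non-contractible interface, then $H^\delta=\Z\alpha$, where $\pm\alpha$ is its class.

By Lemma \ref{lem:tail} we may sum \eqref{eq:pinson1} over all classes $\pm\alpha$. For an integer $d$ we have $\cos(2\pi d/3)=\frac32\1_{3|d}-\frac12$ and $(-1)^d=2\cdot\1_{2|d}-1$. Also $\cG_g(l\omega)=l^{-1}\cG_{l^2g}(\omega)$. The sum is therefore
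$$
\sum_{\omega\in\Lambda}\Big(\cos\frac{2\pi\gcd(\omega)}3-(-1)^{\gcd(\omega)}\Big)\cG_{2/3}(\omega)=\frac{Z(6)-Z(2/3)}2-\big(Z(8/3)-Z(2/3)\big).
$$
The first term on the right equals $1$ by Lemma \ref{lem:euler}, and \eqref{eq:pinson2} follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:moments}}

Identify the lattice torus with $\C^*/q_\delta^\Z$, where $q_\delta\to q$. Distances are measured in the flat metric of the cylinder. Call an interface of class $\pm\alpha$ positive if its lifts to $\C^*$ are positive. Positive and negative interfaces alternate, and each black cluster of class $\alpha$ is bounded by exactly one positive interface of that class. So $M$ is the number of positive interfaces of class $\pm\alpha$.

The quantity $j\binom Mj$ counts the sets of $j$ such interfaces with one marked element. Lift the marked one to the unique loop $L_j$ with $|q_\delta|<\|L_j\|\le1$. Each of the others has a unique lift between $q_\delta^{-1}L_j$ and $L_j$. Listing them in order, we get
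\begin{equation}\label{eq:tuple}
q_\delta^{-1}L_j\succ L_1\succ\dots\succ L_j,\qquad|q_\delta|<\|L_j\|\le1 .
\end{equation}
Let $\cO^\delta_\eps$ be the set of tuples of loops winding once around $0$ that satisfy \eqref{eq:tuple}, and such that consecutive loops in \eqref{eq:tuple} are at distance more than $\eps$. Define $\cO_\eps$ in the same way with $q$ in place of $q_\delta$. Let $N_\eps$ be the number of marked sets whose lift lies in $\cO^\delta_\eps$.

\para{Separated loops.}
Let $\delta$ be much smaller than $\eps$, and consider a tuple of simple lattice loops in $\cO^\delta_\eps$. A loop is a positive interface when the hexagons adjacent to it have prescribed colours. The hexagons adjacent to $L_1,\dots,L_j$ project to distinct hexagons of the torus. So the probability that all $j$ projections are positive interfaces is $\prod_i\mu^\delta(\{L_i\})$, and
$$
\E[N_\eps]=(\mu^\delta)^{\otimes j}(\cO^\delta_\eps).
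$$
All the loops involved have $\|L_i\|$ in a fixed compact subset of $(0,\infty)$. The order of disjoint loops that wind around $0$ is stable under small uniform perturbations, and $\mu$ does not charge the level sets of $\|L\|$. By Lemma \ref{lem:cyl} and the portmanteau theorem,
$$
\mu^{\otimes j}(\cO_{2\eps})\le\liminf_{\delta\to0}\E[N_\eps]\le\limsup_{\delta\to0}\E[N_\eps]\le\mu^{\otimes j}(\cO_{\eps/2}).
$$
As $\eps\to0$, both bounds tend to $\mu^{\otimes j}(\cO_0)$, which equals $t\Tr_j(q)$ by \eqref{eq:fund}.

\para{Loops that almost touch.}
If $N_\eps\ne j\binom Mj$, then two distinct lifts of positive interfaces are within distance $\eps$ of each other. They may be two lifts of the same interface. In any case a lift of a negative interface separates them, so three distinct lifts meet a ball of radius $\eps$. Each of them winds around the cylinder, and so leaves the concentric ball of radius $r_0$, where $r_0$ is fixed and small enough for this ball to embed in the torus. This produces six alternating arms.

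By (P1), the probability of this event tends to $0$ as $\delta\to0$ and then $\eps\to0$. Since $0\le j\binom Mj-N_\eps\le M^j$, the Cauchy--Schwarz inequality and Lemma \ref{lem:tail} show that $\E[j\binom Mj-N_\eps]$ tends to $0$ in the same limit.\qed

\section{The torus partition function of simple CLE}\label{sec:cle}

In this section $\kappa\in(8/3,4]$. Let $\ell_1,\dots,\ell_k$ be disjoint non-contractible simple loops on $T$. Choose annular neighbourhoods $A_i\supset\ell_i$ with disjoint closures. Call a Brownian loop on $T$ \emph{admissible} if it avoids all the $\ell_i$, or if it is contained in one of the $A_i$. Set
$$
\mathfrak m=\lim_{s\to0}\Big(\ml_T(\gamma\text{ is admissible and has duration}>s)-\frac{\Im\tau}{2\pi s}\Big).
$$
The subtracted term is the bulk divergence, which is proportional to the area of $T$. We check below that the limit exists.

\begin{defn}\label{def:Z}
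The SLE$_\kappa$ measure on $k$-tuples of disjoint non-contractible loops of $T$ is given, on the set $\{\ell_i\subset A_i\text{ for all }i\}$, by $e^{c\mathfrak m/2}\prod_i\sigma_{A_i}(d\ell_i)$. The CLE$_\kappa$ measure is obtained by multiplying it by $\frac1{k!}\prod_A\varpi(A)$, where $A$ runs over the $k$ annular components of $T\setminus\bigcup_i\ell_i$. The mass that the CLE$_\kappa$ measure gives to the loops of class $\pm\alpha$ is $\cZ_{\alpha,k}$.
\end{defn}

By \eqref{eq:restr}, these measures do not depend on the choice of the $A_i$. For $k=1$ the first one is the Malliavin--Kontsevich--Suhov measure of $T$, evaluated in the flat metric. The factor $\varpi(A)$ expresses that $A$ contains no further non-contractible loop, exactly as in Lemma \ref{lem:soup}.

To use Theorem \ref{thm:trace}, we need a scale invariant reference measure and a density that is defined for every loop. For a simple loop $\ell$ around $0$, let $D_\ell=2\|\ell\|\D$, and for $D\supset\ell$ set
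$$
W(D,\ell)=e^{\frac c2m(\ell;D_\ell,D)} .
$$
By \eqref{eq:restr} and the additivity of $m$, there is a single measure $\sigma$ on loops around $0$ such that $\sigma_D=W(D,\cdot)\,\sigma$ on $\{\ell\subset D\}$ for all $D$. It is invariant under $z\mapsto az$. For simply connected $D\ni0$, let
$$
K(D,\ell)=\1_{\{\ell\subset D\}}\,W(D,\ell)\,\varpi\big(D\setminus\overline{U(\ell)}\big).
$$
For a chain $X=(\ell_1\succ\dots\succ\ell_k)$, define
$$
K(D,X)=K(D,\ell_1),\qquad\nu(dX)=\sigma(d\ell_1)\prod_{i=2}^kK(U(\ell_{i-1}),\ell_i)\,\sigma(d\ell_i).
$$
By Lemma \ref{lem:soup}, $\nu_D$ is the law of the first $k$ loops around $0$ of a nested CLE$_\kappa$ in $D$. The two theorems now reduce to the following statements.

\begin{lemma}\label{lem:hyp}
The pair $(\nu,K)$ satisfies (H1)--(H4), with $p=p_k$.
\end{lemma}

\begin{prop}\label{prop:lift}
Let $q=q_\alpha$. Take the CLE$_\kappa$ measure on sets of $k$ loops of class $\pm\alpha$, and mark one of the loops in all $k$ possible ways. Lift the marked loop to $\ell_k$ with $|q|<\|\ell_k\|\le1$, and lift the others so that $q^{-1}\ell_k\succ\ell_1\succ\dots\succ\ell_k$. The resulting measure on chains is
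$$
|q|^{-c/12}\,K\big(q^{-1}U(X),X\big)\,\1_{\{|q|<\|\ell_k\|\le1\}}\,\nu(dX).
$$
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:cle} and \ref{thm:glue}]
By Proposition \ref{prop:lift} and \eqref{eq:fund}, we have $k\cZ_{\alpha,k}=t_\alpha|q|^{-c/12}\Tr(q)$. Theorem \ref{thm:trace} then gives \eqref{eq:master}, and Lemma \ref{lem:theta} turns it into \eqref{eq:Zk}. The second formula of Theorem \ref{thm:cle} follows from \eqref{eq:cheb}, since every $\omega\ne0$ is $\pm j\alpha$ for a unique class $\pm\alpha$ and a unique $j\ge1$.

In Theorem \ref{thm:glue}, the pair formed by $Y=(\ell_1,\dots,\ell_k)$ and $\theta=\arg q$ has law $\nu_\D(dY)\,d\theta/2\pi$. By Proposition \ref{prop:jac}, the pair $(f(Y),\theta)$ has law
$$
E(q)\,K\big(q^{-1}U(X),X\big)\,\nu(dX)\,\frac{d\theta}{2\pi}.
$$
So, given $q$, the chain $f(Y)/|q|$ has a law proportional to $K(q^{-1}U(X),X)\nu^\sharp(dX)$, which is rotation invariant. After a uniform shift, its projection is the normalised projection of the measure in Proposition \ref{prop:lift}.
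\end{proof}

\subsection{Proof of Proposition \ref{prop:lift}}

Write $t=t_\alpha$. Extend the lifts $\ell_i$ and $A_i$ to all $i\in\Z$ by $\ell_{i+k}=q\ell_i$ and $A_{i+k}=qA_i$. An admissible Brownian loop on $T$ lies in an annulus of class $\alpha$, so it lifts to a closed loop of the cylinder. Thus admissible loops correspond to translation classes of loops on the cylinder that avoid all the $\ell_i$ or lie in one $A_i$. We compute their mass per period by subtraction.

The mass per period of all loops of the cylinder $\C/\alpha\Z$ with duration more than $s$ is
$$
\Im\tau\int_s^\infty\frac1{2\pi u}\sum_{l\in\Z}e^{-l^2|\alpha|^2/2u}\,\frac{du}u=\frac{\Im\tau}{2\pi s}+\Im\tau\sum_{l\ne0}\frac1{\pi l^2|\alpha|^2}+o(1)=\frac{\Im\tau}{2\pi s}+\frac t6+o(1).
$$
For a loop $\gamma$ of the cylinder that is not admissible, let $i$ be the smallest index such that $\gamma$ meets $\ell_i$. Then $\gamma\subset U(\ell_{i-1})$ and $\gamma\not\subset A_i$. Conversely, every loop that meets $\ell_i$ and has these two properties arises in this way. Each translation class has exactly one representative with $1\le i\le k$. By the conformal invariance of $\ml$, and since the point $0$ is polar, the limit defining $\mathfrak m$ exists and
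$$
\mathfrak m=\frac t6-\sum_{i=1}^km\big(\ell_i;U(\ell_{i-1}),A_i\big).
$$
Now $e^{ct/12}=|q|^{-c/12}$ and $\sigma_{A_i}=W(A_i,\cdot)\sigma$. By the additivity of $m$, for every tuple of loops,
$$
W(A_i,\ell_i)\,e^{-\frac c2m(\ell_i;U(\ell_{i-1}),A_i)}=W(U(\ell_{i-1}),\ell_i).
$$
The components of the complement of the loops in $T$ are conformally equivalent to the annuli $U(\ell_{i-1})\setminus\overline{U(\ell_i)}$, for $1\le i\le k$. Hence the lifted measure is
$$
|q|^{-c/12}\,\1_{\{|q|<\|\ell_k\|\le1\}}\prod_{i=1}^kK(U(\ell_{i-1}),\ell_i)\,\sigma(d\ell_i),\qquad\ell_0=q^{-1}\ell_k .
$$
This is the measure in the statement.\qed

\subsection{Proof of Lemma \ref{lem:hyp}}

Hypothesis (H1) is the conformal invariance of nested CLE$_\kappa$.

\para{Local bounds.}
Suppose that $\CR(\ell)\ge1$ and $\|\ell\|\le R$. A Brownian loop that meets $\ell$ and leaves $D_\ell$ has diameter at least $1$, so $W(2R\D,\ell)$ is bounded from below. So is $\varpi(2R\D\setminus\overline{U(\ell)})$, because $U(\ell)\supset\frac14\D$. Since $K(2R\D,\cdot)\sigma$ is a probability measure, these loops have finite $\sigma$-measure. This gives the first part of (H2).

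Suppose next that $\ell\subset f(r\D)$. By Koebe's distortion theorem, the distance from $\ell$ to $\partial f(\D)$ is at least $c_r\|\ell\|$, where $c_r>0$ depends only on $r$. So $m(\ell;D_\ell,f(\D))$ is at most the mass of the loops in $D_\ell$ with diameter at least $c_r\|\ell\|$. By scale invariance this is a finite constant depending only on $r$. As $\varpi\le1$, the second part of (H2) follows.

\para{Continuity.}
Let $f_j\to f$ and $\ell\subset f(\D)$. Fix a smooth Jordan domain $D'\supset\ell$ whose closure lies in $f(\D)$. For large $j$,
$$
W(f_j(\D),\ell)=W(D',\ell)\,e^{-\frac c2m(\ell;f_j(\D),D')}.
$$
Here $m(\ell;f_j(\D),D')$ is the mass of the Brownian loops in $\D$ that meet both $f_j^{-1}(\ell)$ and $f_j^{-1}(\partial D')$. These two curves converge uniformly to disjoint curves. Almost every Brownian loop either misses a given curve or meets all sufficiently close curves, because it makes arbitrarily small circuits around a point where it hits the curve. So this mass converges by dominated convergence. The modulus of the annulus between $f_j^{-1}(\ell)$ and $\partial\D$ also converges, and $\varpi$ is continuous by Lemma \ref{lem:soup}. This proves (H3).

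\para{Conformal radius.}
Consider a CLE$_\kappa$ in $\D$. Remove from $r\D$ all the loops that are not contained in $r\D$, together with their interiors. On the event $\{\ell_1\subset r\D\}$, let $U_r$ be the component of $0$ in the interior of what remains, and let $e^{-b_r}$ be its conformal radius seen from $0$. By the restriction property of CLE \cite{SW}, given $U_r$ the loops inside $U_r$ form a CLE$_\kappa$. Hence
$$
p^{(r)}(s)=\E\big[p_k(s-b_r)\,\1_{\{\ell_1\subset r\D\}}\big],
$$
which is continuous in $s$. In the same way,
$$
\E\big[e^{-b_r}\1_{\{\ell_1\subset r\D\}}\big]\,\E[e^{-B}]=\E\big[\CR(\ell_1)\1_{\{\ell_1\subset r\D\}}\big].
$$
As $r\uparrow1$ the right-hand side tends to $\E[e^{-B}]$, so $b_r\to0$ in probability. Since $p_k$ is bounded and continuous, $p^{(r)}\to p_k$ pointwise. This proves (H4).\qed

\end{document}
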